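\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent Proof:\ \ }{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{Complete intersections of arbitrary multidegree\\ with ample cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider complete intersections whose equations may have small degree, and study the positivity of their cotangent bundles. We show that a general complete intersection of dimension $n$ and codimension at least $320n+160$ has ample cotangent bundle as soon as none of its equations is linear. In particular, there are complete intersections of quadrics with ample cotangent bundle in every dimension. The bound on the codimension is optimal up to a constant factor. Further, we construct symmetric differentials on covers of projective space whose ramification indices may all be equal to $2$. We also deduce that in each dimension, a general complete intersection is Kobayashi hyperbolic for all but finitely many multidegrees.
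\end{abstract}

\section{Introduction}

\subsection{Ample cotangent bundles}
All varieties in this paper are defined over $\C$. For a smooth projective variety $Y$, we write $\PP(T_Y)$ for the bundle of tangent lines and $\OO_{\PP(T_Y)}(1)$ for the dual of its tautological line bundle. The cotangent bundle $\Omega_Y$ is {\bf ample} if $\OO_{\PP(T_Y)}(1)$ is ample. Then $Y$ is Kobayashi hyperbolic ([KO]), and all of its subvarieties are of general type (cf.\ [L], \S6.3). A {\bf symmetric differential} with values in a line bundle $L$ is a global section of some $S^\beta\Omega_Y\otimes L$. We say that a property holds for the {\bf general} member of a family if it holds on a non-empty Zariski open set of parameters.

Let $Y\subset\PP^{n+c}$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\ldots,d_c)$. By a theorem of Schneider [SC], $\Omega_Y$ can only be ample if $c\geq n$. Debarre [DE] conjectured that for $c\geq n$, the general $Y$ has ample cotangent bundle when all $d_j$ are large. This was proved for surfaces by Brotbek [B1], and in all dimensions by Xie [X] and by Brotbek and Darondeau [B--D]. The degree bounds coming from the two general proofs grow faster than exponentially in $n+c$; see also [DG].

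Much smaller degrees were reached by Coskun and Riedl [C--R], whose work is the closest to ours. For $c>2n-2$, their lower bound on the $d_j$ has the shape
\[2+O\Bigl(\frac{n^2}{c-2n+2}\Bigr)\;.\]
It admits cubic equations once $c$ is of order $n^2$, but it does not admit quadrics, however large $c$ is. For surfaces, Garcia-Fritz and Urz\'ua [G--U] constructed hyperbolic complete intersections of every multidegree with $c\geq 8$ and all $d_j\geq 2$. This is a weaker property than ampleness of $\Omega_Y$.

So two questions remain. Is any hypothesis on the degrees needed when the codimension is large? If not, does a codimension proportional to $n$ suffice? To our knowledge, it has been open whether complete intersections of quadrics with ample cotangent bundle exist in all dimensions. We will answer both questions.

\subsection{Complete intersections of low degree}
Our main result holds in an arbitrary ambient variety.

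\begin{theorem}\label{main}
Take integers $n\geq 1$ and
\[c\>\geq\>320n+160\;.\]
Let $M$ be a smooth projective variety of dimension $n+c$ and $A$ a very ample line bundle on $M$. Take any integers $d_1,\ldots,d_c\geq 2$. Then the common zero scheme of general sections $s_j\in H^0(M,A^{d_j})$, $1\leq j\leq c$, is smooth of dimension $n$ and has ample cotangent bundle.
\end{theorem}

Taking $M=\PP^{n+c}$ and $d_1=\ldots=d_c=2$, we obtain:

\begin{corollary}\label{quadrics}
If $c\geq 320n+160$, then a general complete intersection of $c$ quadrics in $\PP^{n+c}$ has ample cotangent bundle.
\end{corollary}

The condition $d_j\geq 2$ cannot be dropped, as linear subspaces show. By Schneider's theorem, the bound on $c$ has the right order of magnitude. For quadrics one even needs $c\geq 2n-1$, since otherwise $Y$ contains a line ([D--M]). We do not claim that the constant $320$ is close to the truth. Our theorem says nothing about the range $n\leq c<320n+160$, and for small $n$ and degrees at least $3$, the codimension bound of [C--R] is better than ours.

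\subsection{Ramified covers of projective space}
Let $\pi:X\to\PP^e$ be a finite surjective morphism, where $X$ is smooth and projective. We call $\pi$ {\bf completely ramified} over a hypersurface $D$ if every prime divisor that appears in $\pi^*D$ has multiplicity at least $2$. Theorem~\ref{main} will be derived from the following result.

\begin{theorem}\label{covers}
Take $e\geq 2$, $k\geq 160(e+1)$, and any integers $d_1,\ldots,d_k\geq 1$. Then general hypersurfaces $D_1,\ldots,D_k\subset\PP^e$ of these degrees have the following property. Let $\pi:X\to\PP^e$ be completely ramified over each $D_j$, and let $v$ be a tangent vector of $X$ with $d\pi(v)\neq 0$. Then there are integers $a,\beta\geq 1$ and a symmetric differential
\[\omega\>\in\> H^0\bigl(X,\,S^\beta\Omega_X\otimes\pi^*\OO(-a)\bigr)\quad\mbox{ such that }\quad\omega(v)\neq 0\;.\]
\end{theorem}

In the language of orbifolds, this implies that the cotangent bundle of $(\PP^e,\sum_j\frac12 D_j)$ is ample modulo the boundary. For hyperplanes, Darondeau and Rousseau [D--R] proved ampleness modulo the boundary with $\binom{e+2}{2}$ components of multiplicity at least $2e+2$, and bigness for multiplicity at least $3$ and sufficiently many components. Theorem~\ref{covers} covers multiplicity $2$, with a number of components that is linear in $e$.

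\subsection{Hyperbolicity}\label{secthyp}
Kobayashi's conjecture for hypersurfaces has an analogue for complete intersections. It predicts that the general one is hyperbolic once $\sum_j(d_j-1)>2n$ (cf.\ [DM], [G--U]). For quadrics, Corollary~\ref{quadrics} confirms this up to a constant factor. For arbitrary degrees, we will prove in Section~\ref{sectprhyp}:

\begin{theorem}\label{hyp}
Fix $n\geq 1$. For all but finitely many tuples $(d_1,\ldots,d_c)$ of integers $d_j\geq 2$, of any length $c\geq 1$, a general complete intersection of this multidegree in $\PP^{n+c}$ is Kobayashi hyperbolic.
\end{theorem}

\subsection{The main tool in the proofs}
The tangent lines of $\PP^e$ that are tangent to $D_j$ form a subvariety of codimension $2$ in $\PP(T_{\PP^e})$. We need a polynomial of small degree which vanishes to high order along all of these subvarieties. If one adds up the numbers of linear conditions that they impose, then one needs $k$ to be of order $e^2$. The following theorem shows that the losses can be multiplied instead. For a homogeneous ideal $J$ in a polynomial ring, we denote by $H_J(z)=\sum_i(\dim J_i)z^i$ the {\bf Hilbert series} of the ideal itself. It converges for $0<z<1$.

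\begin{theorem}\label{hilb}
Let $R$ be a polynomial ring in $r$ variables over a field. For $1\leq j\leq k$, let $I_j=(f_j,g_j)$ be an ideal of height $2$, generated by forms of degrees $d_j\geq 1$ and $2d_j$. Assume that $I_i+I_j$ has height at least $3$ for $i\neq j$. Take positive integers $\sigma_j$ and set $J=\bigcap_j I_j^{\sigma_j}$. Then for $0<z<1$,
\[H_J(z)\>\geq\>\frac{1}{(1-z)^r}\,\prod_{j=1}^k z^{d_j\sigma_j}\bigl(1+z^{d_j}-z^{d_j(\sigma_j+1)}\bigr)\;.\]
\end{theorem}

Evaluating an inequality of Hilbert series at a real number is an idea of Golod and Shafarevich [G--S]. The other steps in our proofs adapt known methods. Ramification is used to remove poles of symmetric differentials as in Vojta's work on intersections of quadrics [VJ] and in [G--U]. Base points are removed by means of the slanted vector fields of Siu [SI]. These go back to Voisin [VO], were developed in [P], [M] and [DA], and were applied to cotangent bundles in [B1] and [C--R]. Finally, we pass from one example to the general member by the openness of ampleness, as in [X] and [B--D]. What Theorem~\ref{hilb} adds is a polynomial whose {\it total} degree is so small that we can afford to differentiate away its multiplicity at every point.

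\section{Some preliminaries}

\subsection{Symmetric differentials}
Let $x=(x_0,\ldots,x_e)$ and $u=(u_0,\ldots,u_e)$ be two sets of variables. For a form $F\in\C[x]$ of degree $d\geq 1$, we set
\[F'\>:=\>\sum_i u_i\frac{\partial F}{\partial x_i}\qquad\mbox{and}\qquad I(F)\>:=\>\bigl(F,\,(F')^2\bigr)\>\subset\>\C[x,u]\;.\]
We will use the derivation
\[\theta\>:=\>\sum_i x_i\frac{\partial}{\partial u_i}\;.\]
We have $\theta F=0$ and $\theta F'=d\cdot F$, so $\theta$ maps $I(F)$ into itself. If $Q$ is bihomogeneous of bidegree $(\alpha,\beta)$ in $(x,u)$ and $\theta Q=0$, then
\begin{equation}\label{transf}
Q(gx,\,gu+tx)\>=\>g^{\alpha+\beta}\,Q(x,u)
\end{equation}
identically in $g$ and $t$.

\begin{lemma}\label{divide}
Let $F_1,\ldots,F_k\in\C[x]$ be pairwise coprime forms of degrees $d_j$, and let $\pi:X\to\PP^e$ be completely ramified over their zero divisors. Take $Q\in\bigcap_j I(F_j)^{\sigma_j}$ of bidegree $(\alpha,\beta)$ with $\theta Q=0$. Then
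\begin{equation}\label{omega}
\omega\>=\>\frac{Q(x,dx)}{\prod_j F_j(x)^{\sigma_j}}
\end{equation}
defines a global section of $S^\beta\Omega_X\otimes\pi^*\OO(\alpha+\beta-\sum_j d_j\sigma_j)$. Here, $x$ stands for any local lifting of $\pi$ to $\C^{e+1}\setminus\{0\}$.
\end{lemma}

\begin{proof}
By (\ref{transf}), the expression (\ref{omega}) defines a rational section of this bundle. As $X$ is smooth, it is enough to show that it has no pole along any prime divisor $E$. Since $\pi$ is finite and the $F_j$ are pairwise coprime, at most one of the functions $F_j(x)$ vanishes along $E$. Suppose that $F_j(x)$ vanishes to order $\nu>0$. Then $\nu\geq 2$, and the $1$-form $F_j'(x,dx)=d(F_j(x))$ vanishes along $E$ to order at least $\nu-1\geq\nu/2$. Thus, both generators of $I(F_j)$ vanish to order at least $\nu$ after the substitution $u=dx$. Consequently, $Q(x,dx)$ vanishes to order at least $\sigma_j\nu$, which is the order of the denominator.
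\end{proof}

We also need a standard criterion for ampleness.

\begin{lemma}\label{crit}
Let $H$ be an ample line bundle on the smooth projective variety $Y$. Assume that for each tangent vector $v\neq 0$ there are $a,\beta\geq 1$ and $\omega\in H^0(Y,S^\beta\Omega_Y\otimes H^{-a})$ with $\omega(v)\neq 0$. Then $\Omega_Y$ is ample.
\end{lemma}

\begin{proof}
On $\PP(T_Y)$, let $\xi$ be the class of $\OO_{\PP(T_Y)}(1)$ and $h$ the pullback of the class of $H$. By quasi-compactness, finitely many of the given sections $\omega_i$, of classes $\beta_i\xi-a_ih$, have no common zero. Set $\varepsilon=\min_i a_i/\beta_i$. On any irreducible curve, some $\omega_i$ does not vanish identically. Since $h$ is nef, it follows that $\xi-\varepsilon h$ is nef. For large $t$, the class $\xi+th$ is ample. Now $\xi$ is a combination of these two classes with positive coefficients, so it is ample.
\end{proof}

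\subsection{Powers of an ideal with two generators}
Let $R$ be a polynomial ring over a field. Take coprime forms $f,g\in R$ of degrees $d\geq 1$ and $2d$, and set $I=(f,g)$.

\begin{lemma}\label{power}
For every $\sigma\geq 1$, the following assertions hold.
\par\smallskip
(a)\ \ All associated primes of $R/I^\sigma$ have height $2$.
\par\smallskip
(b)\ \ If $J$ is a homogeneous ideal and no associated prime of $R/J$ contains $I$, then
\[H_{I^\sigma J}(z)\>=\>z^{d\sigma}\bigl(1+z^d-z^{d(\sigma+1)}\bigr)\,H_J(z)\;.\]
\end{lemma}

\begin{proof}
Map $R^{\sigma+1}$ onto $I^\sigma$ by sending the basis vector $e_i$ to $f^{\sigma-i}g^i$, for $0\leq i\leq\sigma$. If $\sum_i h_if^{\sigma-i}g^i=0$, then $f$ divides $h_\sigma$. By induction on $\sigma$, the kernel is therefore generated by the vectors $ge_{i-1}-fe_i$, $1\leq i\leq\sigma$. Let $\Phi$ be the matrix with these columns. Its maximal minors are the elements $\pm f^{\sigma-i}g^i$. So we have an exact sequence
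\[0\longrightarrow R^\sigma\stackrel{\Phi}{\longrightarrow}R^{\sigma+1}\longrightarrow I^\sigma\longrightarrow 0\;.\]
Hence $R/I^\sigma$ has projective dimension at most $2$. By the Auslander--Buchsbaum formula, its associated primes have height at most $2$. They all contain $I$, which proves (a).

In the situation of (b), prime avoidance shows that $I^\sigma$ contains a non-zerodivisor on $R/J$. By Cramer's rule, $I^\sigma$ annihilates the kernel of the map induced by $\Phi$ on $(R/J)^\sigma$. So this kernel is zero. In other words, if all entries of $\Phi b$ lie in $J$, then so do all entries of $b$. We obtain the exact sequence
\[0\longrightarrow J^{\oplus\sigma}\stackrel{\Phi}{\longrightarrow}J^{\oplus(\sigma+1)}\longrightarrow I^\sigma J\longrightarrow 0\;.\]
It is graded if we give $e_i$ the degree $d(\sigma+i)$ and the $i$-th column of $\Phi$ the degree $d(\sigma+i+1)$. With $q=z^d$, assertion (b) now follows from
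\[\sum_{i=0}^\sigma q^{\sigma+i}-\sum_{i=1}^\sigma q^{\sigma+i+1}\>=\>q^\sigma\bigl(1+q-q^{\sigma+1}\bigr)\;.\]
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{hilb}}
We use induction on $k$. For $k=0$ we have $J=R$, and equality holds. Now let $k\geq 1$ and set $J_0=\bigcap_{j<k}I_j^{\sigma_j}$. The module $R/J_0$ embeds in $\bigoplus_{j<k}R/I_j^{\sigma_j}$. By part (a) of Lemma~\ref{power}, each of its associated primes has height $2$ and contains some $I_j$ with $j<k$. Since $I_j+I_k$ has height at least $3$, such a prime does not contain $I_k$. As $J\supseteq I_k^{\sigma_k}J_0$, part (b) of the lemma yields
\[H_J(z)\>\geq\>z^{d_k\sigma_k}\bigl(1+z^{d_k}-z^{d_k(\sigma_k+1)}\bigr)\,H_{J_0}(z)\qquad\mbox{for }0<z<1\;.\]
The factor in front of $H_{J_0}(z)$ is positive, so we may insert the induction hypothesis.\hfill$\Box$

\subsection{Proof of Theorem~\ref{covers}}
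We first treat exactly
\[\ell\>:=\>159(e+1)\]
hypersurfaces, and we let their equations vary. Let $V_d$ be the space of forms of degree $d$ in auxiliary variables $T=(T_0,\ldots,T_e)$. Let $\cA$ be the coordinate ring of the affine space
\[W\>:=\>\C^{e+1}\times\C^{e+1}\times V_{d_1}\times\ldots\times V_{d_\ell}\;,\]
whose points we write as $(x,u,F_1,\ldots,F_\ell)$. Degrees and bidegrees in $\cA$ always refer to $x$ and $u$ only. Let $f_j,f_j'\in\cA$ be the functions $F_j(x)$ and $F_j'(x,u)$, and set
\[I_j\>:=\>\bigl(f_j,\,(f_j')^2\bigr)\>\subset\>\cA\;.\]

\begin{proposition}\label{interp}
There are positive integers $\sigma_1,\ldots,\sigma_\ell$ and a non-zero bihomogeneous $P\in\bigcap_j I_j^{\sigma_j}$ with $\theta P=0$ whose total degree $m$ satisfies
\[3m\><\>\sum_j d_j\sigma_j\;.\]
\end{proposition}

\begin{proof}
Let $K$ be the function field of $V_{d_1}\times\ldots\times V_{d_\ell}$, and set $R=K[x,u]$. This ring has $r=2(e+1)$ variables. The hypersurfaces $f_j=0$ in $\PP^e_K$ are generic, hence smooth and without common components. So over each point $x\neq 0$ with $f_j(x)=0$, the equation $f_j'=0$ is a non-trivial linear condition on $u$. The locus $x=0$ has codimension $e+1\geq 3$. It follows that $I_jR$ has height $2$, and that $(f_i,f_j,f_j')R$ has height at least $3$ for $i\neq j$. Thus, Theorem~\ref{hilb} applies to the ideals $I_jR$.

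Let $s$ be a common multiple of all $d_j$. We set $\sigma_j=s/d_j$ and $J=\bigcap_jI_j^{\sigma_j}R$, and we let $m$ be the least degree of a non-zero form in $J$. Set
\[z=(6/7)^{1/s}\qquad\mbox{and}\qquad y=z^{1/4}\;.\]
Then $0<z<y<1$ and $1-z\leq 4(1-y)$. Hence,
\[H_J(z)\>\leq\>(z/y)^m\,H_J(y)\>\leq\>\frac{(z/y)^m}{(1-y)^r}\>\leq\>\frac{16^{e+1}\,(6/7)^{3m/(4s)}}{(1-z)^r}\;.\]
Suppose that $3m\geq\sum_jd_j\sigma_j=\ell s$. Then Theorem~\ref{hilb} gives
\begin{equation}\label{num}
\prod_{j=1}^\ell\frac67\Bigl(1+\frac17\,z^{d_j}\Bigr)\>\leq\>\Bigl(16\cdot(6/7)^{159/4}\Bigr)^{e+1}.
\end{equation}
For $s\to\infty$, the left hand side tends to $(48/49)^{159(e+1)}$. On the other hand,
\[159\,\log\frac{49}{48}+\log 16\><\>6.06\><\>6.12\><\>\frac{159}{4}\,\log\frac76\;.\]
So (\ref{num}) is false for large $s$. We fix such an $s$; then $3m<\sum_jd_j\sigma_j$.

Since $J$ is bihomogeneous, it contains a non-zero bihomogeneous $P$ of total degree $m$. The derivation $\theta$ maps $J$ into itself, preserves the total degree and lowers the degree in $u$. Replacing $P$ by the last non-zero term of the sequence $P,\theta P,\theta^2P,\ldots\,$, we achieve that $\theta P=0$. Finally, we multiply $P$ by a non-zero polynomial in the coefficients of the $F_j$ to clear all denominators, so that $P$ lies in each of the ideals $I_j^{\sigma_j}$ of $\cA$.
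\end{proof}

Next, we provide the vector fields with which we will differentiate $P$.

\begin{lemma}\label{fields}
There is a finite set $\mathcal D$ of derivations of $\cA$ with the following properties:
\par\smallskip
(a)\ \ each of them commutes with $\theta$ and maps every $I_j$ into itself,
\par\smallskip
(b)\ \ each of them is bihomogeneous and raises the total degree by at most $2$,
\par\smallskip
(c)\ \ they span the tangent space of $W$ at every point at which $x$ and $u$ are linearly independent and $F_j(x)\neq 0$ for all $j$.
\end{lemma}

\begin{proof}
Fix $j$ and write $F=F_j$ and $d=d_j$. A polynomial map $G:W\to V_d$ defines a vector field $\partial_G$ on $W$, which has component $G$ in the factor $V_{d_j}$ and component $0$ in all other factors. It kills $f_i$ and $f_i'$ for $i\neq j$, and
\[\partial_Gf_j\>=\>G|_{T=x}\;,\qquad\partial_Gf_j'\>=\>\sum_iu_i\,\frac{\partial G}{\partial T_i}\Big|_{T=x}\;.\]
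Let $\lambda,\tilde\lambda$ run through the $2\times2$ minors of the matrix with rows $x,T$. Let $\mu$ run through the $3\times3$ minors of the matrix with rows $x,u,T$. We regard these as linear forms in $T$. We use the following maps $G$:
\[\begin{array}{llll}
 & G & \partial_Gf_j & \partial_Gf_j'\\[4pt]
\mbox{(i)} & F(T) & f_j & f_j'\\[3pt]
\mbox{(ii)} & \lambda(T)\sum_ix_i\,\frac{\partial F}{\partial T_i}(T)\quad & 0 & d\,\lambda(u)\,f_j\\[3pt]
\mbox{(iii)} & \lambda(T)\,\tilde\lambda(T)\,T^\gamma,\ \ |\gamma|=d-2\quad & 0\quad & 0\\[3pt]
\mbox{(iv)} & \mu(T)\,T^\gamma,\ \ |\gamma|=d-1 & 0 & 0
\end{array}\]
Type (iii) is omitted if $d=1$. The table shows that these fields map $I_j$ into itself. Their coefficients have bidegree $(0,0)$, $(2,0)$ or $(1,1)$, and they are killed by $\theta$. So (a) and (b) hold for them.

Now take a point as in (c). There, the $\lambda$ span the linear forms that vanish at $x$, and the $\mu$ span those that vanish at $x$ and at $u$. In coordinates in which $x$ and $u$ are the first two basis vectors, the forms of types (iii) and (iv) therefore span the same space as all monomials other than $T_0^d$ and $T_0^{d-1}T_1$. This is the common kernel of the two functionals $G\mapsto\partial_Gf_j$ and $G\mapsto\partial_Gf_j'$. Since $F(x)\neq0$, and $\lambda(u)\neq 0$ for some $\lambda$, the table shows that types (i) and (ii) span a complement. So our fields span the factor $V_{d_j}$.

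We let $\mathcal D$ consist of these fields, for all $j$, and of a basis of the fields induced by the natural action of ${\rm GL}_{e+1}$ on $W$. For a matrix $B$, the induced field has the components $Bx$, $Bu$ and $-\sum_i(BT)_i\,\partial F_j/\partial T_i$. It has bidegree $(0,0)$ and commutes with $\theta$. It kills $f_j$ and $f_j'$, because these functions are invariant. If $x$ and $u$ are linearly independent, then $(Bx,Bu)$ runs through all of $\C^{e+1}\times\C^{e+1}$. This proves (c).
\end{proof}

We return to the $k\geq160(e+1)$ hypersurfaces of the theorem. For each subset $S\subset\{1,\ldots,k\}$ with $\ell$ elements, we choose a polynomial $P_S$ by applying Proposition~\ref{interp} to the degrees $d_j$, $j\in S$. We require the equations $F_j$ of the $D_j$ to satisfy:
\par\smallskip\noindent
$\bullet$\ \ the $D_j$ are smooth and $\sum_jD_j$ is a reduced divisor with normal crossings,
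\par\noindent
$\bullet$\ \ for each $S$, substituting the forms $F_j$, $j\in S$, into $P_S$ gives a non-zero polynomial in $x$ and $u$.
\par\smallskip\noindent
These conditions hold for general forms.

Take $\pi$ as in the theorem, and a tangent vector $v$ at $p\in X$ with $d\pi(v)\neq0$. Choose a lifting $x$ of $\pi$ near $p$, and set $x^\circ=x(p)$ and $u^\circ=dx(v)$. These two vectors are linearly independent. At most $e$ of the $D_j$ contain $\pi(p)$, and $k-e\geq\ell$. So we can choose $S$ such that $F_j(x^\circ)\neq0$ for all $j\in S$. Let $P=P_S$, with $m$ and $\sigma_j$ as in Proposition~\ref{interp}, and let
\[w\>=\>\bigl(x^\circ,u^\circ,(F_j)_{j\in S}\bigr)\>\in\>W\;.\]

Let $\nu$ be the order of vanishing of $P$ at $w$. The restriction of $P$ to the affine subspace through $w$ on which the $F_j$ are fixed is a non-zero polynomial of degree $m$. Therefore, $\nu\leq m$. For vector fields $\partial_1,\ldots,\partial_\nu$, the value $(\partial_1\cdots\partial_\nu P)(w)$ is obtained by evaluating the $\nu$-th derivative of $P$ at $w$, which is a non-zero multilinear form, on the vectors $\partial_1(w),\ldots,\partial_\nu(w)$. By part (c) of Lemma~\ref{fields}, we can thus choose $\partial_1,\ldots,\partial_\nu\in\mathcal D$ such that
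\[Q\>:=\>\partial_1\cdots\partial_\nu P\qquad\mbox{satisfies}\qquad Q(w)\neq0\;.\]
By parts (a) and (b), $Q$ lies in $\bigcap_{j\in S}I_j^{\sigma_j}$, is killed by $\theta$, and has a bidegree $(\alpha,\beta)$ with
\[\alpha+\beta\>\leq\>m+2\nu\>\leq\>3m\><\>\sum_{j\in S}d_j\sigma_j\;.\]

We substitute the given forms $F_j$ into $Q$ and apply Lemma~\ref{divide} to the forms $F_j$, $j\in S$. We obtain a section $\omega$ of $S^\beta\Omega_X\otimes\pi^*\OO(-a)$, where $a=\sum_{j\in S}d_j\sigma_j-\alpha-\beta\geq1$. In the chosen trivialization,
\[\omega(v)\>=\>Q(w)\,\prod_{j\in S}F_j(x^\circ)^{-\sigma_j}\>\neq\>0\;.\]
As $\pi^*\OO(1)$ is ample, $\pi^*\OO(-a)$ has no non-zero sections. Hence $\beta\geq1$, and the theorem is proved.\hfill$\Box$

\subsection{Proof of Theorem~\ref{main}}
The tuples $(s_1,\ldots,s_c)$ whose zero scheme is smooth of dimension $n$ form a Zariski open set, and these zero schemes form a smooth projective family over it. In a proper family, the set of fibres on which a given line bundle is ample is open ([L], Theorem~1.2.17). We apply this to the family of the $\PP(T_Y)$. So it suffices to find one tuple whose zero scheme $Y$ is smooth of dimension $n$ with $\Omega_Y$ ample.

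We set $e=2n$; then $e\geq2$ and $c\geq160(e+1)$. Choose forms $F_j$ of degrees $d_j$, $1\leq j\leq c$, for which Theorem~\ref{covers} holds and whose divisors $D_j$ are smooth and cross normally. Consider
\[X\>:=\>\{(x:y)\in\PP^{e+c}\mid y_j^{d_j}=F_j(x)\mbox{ for }1\leq j\leq c\}\;,\]
and let $\hat X\subset\C^{e+c+1}\setminus\{0\}$ be the punctured cone over it. At every point of $\hat X$, the differentials of the $c$ equations are linearly independent. Indeed, if $y_j\neq0$, then the $j$-th one is the only one that involves $dy_j$; and the $dF_j$ with $y_j=0$ are independent because of the normal crossings. So $X$ is a smooth variety. The projection $\pi:X\to\PP^e$, $(x:y)\mapsto x$, is finite and surjective. Since $d_j\geq2$, it is completely ramified over each $D_j$.

We have to avoid the tangent vectors that are killed by $d\pi$. Let $Z$ be the set of all pairs consisting of a point $(x,y)\in\hat X$ and a tangent vector $(u,u')$ of $\hat X$ at this point such that $u\in\C x$. We claim that
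\begin{equation}\label{dimZ}
\dim Z\>\leq\>e+2\;.
\end{equation}
The points of $\hat X$ at which exactly $i$ of the $y_j$ vanish form a set of dimension at most $e+1-i$. At such a point, we subtract a multiple of the tangent vector $(x,y)$ from $(u,u')$ to reach $u=0$. Then the tangent equations give $u'_j=0$ whenever $y_j\neq0$. So the vectors in question form a space of dimension at most $1+i$. This proves (\ref{dimZ}).

Now let $\Lambda=H^0(M,A)^{e+c+1}$. We write its elements as $\tau=(x_0,\ldots,x_e,y_1,\ldots,y_c)$, and we let $Y_\tau\subset M$ be the zero scheme of the sections
\[s_j\>=\>y_j^{d_j}-F_j(x)\>\in\>H^0(M,A^{d_j})\;.\]
For general $\tau$, the following three assertions hold.

\smallskip\noindent
1) {\it The components of $\tau$ have no common zero.} This is true because $e+c+1>\dim M$.

\smallskip\noindent
2) {\it $Y_\tau$ is smooth of dimension $n$.} For each $p\in M$, the linear map $\tau\mapsto\tau(p)$ is surjective. Hence the equations $s_j(p)=0$ define a smooth subscheme of codimension $c$ in the open subset $\tau(p)\neq0$ of $\Lambda\times M$. By generic smoothness and 1), $Y_\tau$ is smooth of dimension $n$ or empty. It is not empty, since $A$ is ample and $c\leq\dim M$.

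\smallskip\noindent
3) {\it There is no non-zero tangent vector $v$ of $M$, at any point $p$, with $(\tau(p),d\tau(v))\in Z$.} Here we use a local trivialization of $A$. The condition does not depend on it, nor on the scaling of $v$. As $A$ is very ample, the linear map
\[\Lambda\longrightarrow\C^{2(e+c+1)}\;,\qquad\tau\mapsto(\tau(p),d\tau(v))\]
is surjective for each $v\neq0$. By (\ref{dimZ}), the preimage of $Z$ has codimension at least $e+2c=2(n+c)$ in $\Lambda$. This is larger than $\dim\PP(T_M)=2(n+c)-1$, which proves 3).

\smallskip
We fix such a $\tau$ and set $Y=Y_\tau$. By 1), $\tau$ defines a morphism $\varphi:Y\to X$ with $(\pi\circ\varphi)^*\OO(1)=A|_Y$. If $v\neq0$ is tangent to $Y$ at $p$, then $d\tau(v)$ is tangent to $\hat X$ at $\tau(p)$. So 3) shows that $d\pi(d\varphi(v))\neq0$. By Theorem~\ref{covers}, there is a section $\omega$ of some $S^\beta\Omega_X\otimes\pi^*\OO(-a)$, with $a,\beta\geq1$, that does not vanish on $d\varphi(v)$. Then $\varphi^*\omega$ is a section of $S^\beta\Omega_Y\otimes A^{-a}|_Y$ that does not vanish on $v$. By Lemma~\ref{crit}, $\Omega_Y$ is ample.\hfill$\Box$

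\subsection{Proof of Theorem~\ref{hyp}}\label{sectprhyp}
If $c\geq320n+160$, then a general complete intersection has ample cotangent bundle by Theorem~\ref{main}, and so it is hyperbolic by [KO].

For the finitely many other values of $c$, we use the main theorem of [B2]: for each $N\geq2$ there is an integer $\delta(N)$ such that a general hypersurface of any degree $d\geq\delta(N)$ in $\PP^N$ is Kobayashi hyperbolic. If $d_j\geq\delta(n+c)$ for some $j$, then a general complete intersection is a closed subvariety of a hyperbolic hypersurface, and hence it is hyperbolic. The remaining tuples satisfy $c<320n+160$ and $d_j<\delta(n+c)$ for all $j$, and there are only finitely many of them.\hfill$\Box$

\bigskip\noindent
{\bf References}
\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\leftmargin}{4.5em}\setlength{\itemsep}{0pt}}
\item[{[B1]}\hfill] Brotbek, D.: {\it Hyperbolicity related problems for complete intersection varieties}, Compos.\ Math.\ {\bf 150} (2014), 369--395
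\item[{[B2]}\hfill] Brotbek, D.: {\it On the hyperbolicity of general hypersurfaces}, Publ.\ Math.\ IH\'ES {\bf 126} (2017), 1--34
\item[{[B--D]}\hfill] Brotbek, D.\ -- Darondeau, L.: {\it Complete intersection varieties with ample cotangent bundles}, Invent.\ Math.\ {\bf 212} (2018), 913--940
\item[{[C--R]}\hfill] Coskun, I.\ -- Riedl, E.: {\it Effective bounds on ampleness of cotangent bundles}, Bull.\ Lond.\ Math.\ Soc.\ {\bf 52} (2020), 237--243
\item[{[DA]}\hfill] Darondeau, L.: {\it Slanted vector fields for jet spaces}, Math.\ Z.\ {\bf 282} (2016), 547--575
\item[{[D--R]}\hfill] Darondeau, L.\ -- Rousseau, E.: {\it Quasi-positive orbifold cotangent bundles: pushing further an example by Junjiro Noguchi}, \'Epijournal G\'eom.\ Alg\'ebrique {\bf 8} (2024)
\item[{[DE]}\hfill] Debarre, O.: {\it Varieties with ample cotangent bundle}, Compos.\ Math.\ {\bf 141} (2005), 1445--1459
\item[{[D--M]}\hfill] Debarre, O.\ -- Manivel, L.: {\it Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math.\ Ann.\ {\bf 312} (1998), 549--574
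\item[{[DM]}\hfill] Demailly, J.-P.: {\it Recent results on the Kobayashi and Green--Griffiths--Lang conjectures}, Jpn.\ J.\ Math.\ {\bf 15} (2020), 1--120
\item[{[DG]}\hfill] Deng, Y.: {\it On the Diverio--Trapani conjecture}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ {\bf 53} (2020), 787--814
\item[{[G--U]}\hfill] Garcia-Fritz, N.\ -- Urz\'ua, G.: {\it Families of explicit quasi-hyperbolic and algebraically hyperbolic surfaces}, Math.\ Z.\ {\bf 296} (2020), 573--593
\item[{[G--S]}\hfill] Golod, E.\ S.\ -- Shafarevich, I.\ R.: {\it On the class field tower} (in Russian), Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ {\bf 28} (1964), 261--272
\item[{[KO]}\hfill] Kobayashi, S.: {\it Negative vector bundles and complex Finsler structures}, Nagoya Math.\ J.\ {\bf 57} (1975), 153--166
\item[{[L]}\hfill] Lazarsfeld, R.: {\it Positivity in algebraic geometry I, II}, Springer, Berlin (2004)
\item[{[M]}\hfill] Merker, J.: {\it Low pole order frames on vertical jets of the universal hypersurface}, Ann.\ Inst.\ Fourier {\bf 59} (2009), 1077--1104
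\item[{[P]}\hfill] P\u{a}un, M.: {\it Vector fields on the total space of hypersurfaces in the projective space and hyperbolicity}, Math.\ Ann.\ {\bf 340} (2008), 875--892
\item[{[SC]}\hfill] Schneider, M.: {\it Symmetric differential forms as embedding obstructions and vanishing theorems}, J.\ Algebraic Geom.\ {\bf 1} (1992), 175--181
\item[{[SI]}\hfill] Siu, Y.-T.: {\it Hyperbolicity in complex geometry}, in: The legacy of Niels Henrik Abel, Springer, Berlin (2004), 543--566
\item[{[VO]}\hfill] Voisin, C.: {\it On a conjecture of Clemens on rational curves on hypersurfaces}, J.\ Differential Geom.\ {\bf 44} (1996), 200--213
\item[{[VJ]}\hfill] Vojta, P.: {\it Diagonal quadratic forms and Hilbert's tenth problem}, Contemp.\ Math.\ {\bf 270} (2000), 261--274
\item[{[X]}\hfill] Xie, S.-Y.: {\it On the ampleness of the cotangent bundles of complete intersections}, Invent.\ Math.\ {\bf 212} (2018), 941--996
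\end{list}
\end{document}
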